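\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\T{\mathbb T}
\def\EE{\mathbb E}
\def\E{\mathcal E}
\def\w{\mathcal W}
\def\F{\mathcal F}
\def\p{\mathcal P}
\def\e{\varepsilon}
\def\one{\mathbf 1}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}

\begin{document}

\title[Stable Bernoulli property]{Stable Bernoulli property for partially hyperbolic toral automorphisms with two-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ergodic toral automorphism $L$ with two-dimensional center is stably Bernoulli: every volume-preserving $C^2$ diffeomorphism which is $C^1$ close to $L$ is isomorphic to a Bernoulli shift. This was known for totally irreducible $L$ and symplectic perturbations that are small in a high regularity. Our perturbations may have zero Lyapunov exponents, and their center foliation need not be absolutely continuous. The main tool is a general criterion for the Bernoulli property in terms of two pasts that share a future. On an arbitrary compact manifold, it yields the Bernoulli property for accessible, dynamically coherent, sufficiently bunched diffeomorphisms whose two-dimensional center has a nonzero exponent and no continuous invariant line field.
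\end{abstract}

\maketitle

\section{Introduction and statements of results}

By a theorem of Katznelson \cite{Kz}, every ergodic automorphism of a torus is isomorphic to a Bernoulli shift. If the automorphism is hyperbolic, the same holds for its volume-preserving $C^2$ perturbations. In the presence of eigenvalues of modulus one, even persistence of ergodicity is a difficult problem, posed by Hirsch, Pugh, and Shub \cite{HPS}. Rodriguez Hertz \cite{RH} solved it for totally irreducible automorphisms with two-dimensional center, and Argentieri and Ulliana \cite{AU} recently removed the irreducibility assumption. These results use KAM theory and require $C^{5}$ or $C^{22}$ smallness of the perturbation.

Persistence of the Bernoulli property has been known only in the symplectic category. In the setting of \cite{RH}, Avila and Viana \cite{AV} proved that a symplectic perturbation is either non-uniformly hyperbolic or conjugate to the automorphism by a volume-preserving homeomorphism. Gogolev, Kalinin, and Sadovskaya \cite{GKS} then showed that this conjugacy is smooth. In both cases the perturbation is Bernoulli for classical reasons. Without a symplectic form there are further possibilities: exactly one center exponent may vanish, and a conjugacy may send the volume to a singular measure. Neither Pesin theory nor Katznelson's theorem applies to such maps. In this paper we prove that they are Bernoulli as well.

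\vskip.1cm
Let $L\in SL(d,\Z)$, and let $\R^d=E^s\oplus E^c\oplus E^u$ be the splitting given by its eigenvalues inside, on, and outside the unit circle. The induced automorphism of $\T^d$ is ergodic exactly when none of the eigenvalues is a root of unity. A measure-preserving map is called {\em Bernoulli} if it is measurably isomorphic to a Bernoulli shift.

\begin{theorem}[Stable Bernoulli property]\label{main}
Let $L:\T^d\to\T^d$ be an ergodic automorphism with $\dim E^c=2$. Then every $C^2$ diffeomorphism of $\T^d$ which preserves the Lebesgue measure and is sufficiently $C^1$ close to $L$ is Bernoulli.
\end{theorem}

For $d\le5$ and $d=7$ an ergodic automorphism is either hyperbolic or has two-dimensional center, see \cite{AU}. This gives a complete answer in these dimensions. Centers of dimension four and higher are not treated in this paper.

\begin{corollary}
If $d\le 5$ or $d=7$, then the conclusion of Theorem \ref{main} holds for every ergodic automorphism of $\T^d$.
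\end{corollary}

The case of exactly one zero exponent does not use the torus. Let $f$ be a diffeomorphism of a compact connected manifold with a $Df$-invariant splitting $\E^s\oplus\E^c\oplus\E^u$ such that, for some Riemannian metric and some $\e>0$,
\begin{equation}\label{bunch}
\|Df|_{\E^s}\|\le e^{-10\e},\qquad \|Df^{\pm1}|_{\E^c}\|\le e^{\e},\qquad \|Df^{-1}|_{\E^u}\|\le e^{-10\e}.
\end{equation}
Such $f$ is partially hyperbolic, and we denote its stable and unstable foliations by $\w^s$ and $\w^u$. It is {\em accessible} if any two points are joined by a path made of finitely many arcs in the leaves of $\w^s$ and $\w^u$. It is {\em dynamically coherent} if there are invariant foliations $\w^{cs}$ and $\w^{cu}$ tangent to $\E^c\oplus\E^s$ and $\E^c\oplus\E^u$. They intersect in the center foliation $\w^c$. By {\em center exponents} we mean the Lyapunov exponents of $Df|_{\E^c}$ for the invariant volume.

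\begin{theorem}[One nonzero center exponent]\label{onezero}
Let $f$ be a volume-preserving, accessible, dynamically coherent $C^2$ diffeomorphism satisfying \eqref{bunch}, with $\dim\E^c=2$. Suppose that at least one center exponent is nonzero and that $\E^c$ contains no continuous $Df$-invariant line field. Then $f$ is Bernoulli.
\end{theorem}

The last two assumptions can be verified on two periodic orbits.

\begin{corollary}\label{periodic}
Let $f$ be as in the first sentence of Theorem \ref{onezero}. Suppose that at one periodic point the return map has a center eigenvalue $\lambda$ with $\lambda^2\notin\R$, and at another one its center eigenvalues have different moduli. Then $f$ is Bernoulli.
\end{corollary}

Theorem \ref{onezero} is deduced from an abstract criterion. Let $T$ be an automorphism of a Lebesgue probability space $(X,\mu)$, and let $\p$ and $\F$ be $\sigma$-algebras, the past and the future. We write $\p_n=T^{-n}\p$ and $\F_n=T^{-n}\F$. The relatively independent joining $\hat\mu$ over $\F$ is the measure on $X\times X$ defined by
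$$
\int \Psi\otimes\Psi'\,d\hat\mu=\int \EE[\Psi|\F]\;\EE[\Psi'|\F]\,d\mu .
$$
We call measurable sets $A$ and $A'$ {\em transverse} if there is $C$ such that
\begin{equation}\label{transv}
\int_{A\times A'}\Psi\otimes\Psi'\,d\hat\mu\le C\,\|\Psi\|_1\|\Psi'\|_1
\quad\text{for all $\p$-measurable }\Psi,\Psi'\ge0 .
\end{equation}

\begin{theorem}[Transversality criterion]\label{crit}
Suppose that $\p_n$, $n\in\Z$, increase and have trivial intersection, and that $\F_n$, $n\in\Z$, decrease and together generate the $\sigma$-algebra of $X$. Suppose that countably many products $A\times A'$ of transverse sets cover $\hat\mu$-almost all of $X\times X$. Then any finite partition measurable with respect to both $\p$ and $\F$ is very weak Bernoulli.
\end{theorem}

The classical proofs of the Bernoulli property rely on absolute continuity of the joint distribution of the past and the future, which fails in the presence of a neutral direction. Theorem \ref{crit} asks for a property of this kind only for two pasts that share a future.

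\vskip.1cm
Burns and Wilkinson \cite{BW} proved that center bunched, essentially accessible, volume-preserving $C^2$ diffeomorphisms have the Kolmogorov property, and Burns asked whether they are Bernoulli \cite[Question 11.11]{Ha}. For perturbations of toral automorphisms the question appears in a preprint version of \cite{Po}. The Kolmogorov property alone does not suffice, even for smooth maps in dimension four \cite{KRV}. Earlier results which allow zero exponents assume, for example, exponential mixing \cite{DKR}, or a Lyapunov stable center together with an absolutely continuous center-stable foliation \cite{Po}. Another approach is to remove zero exponents by a perturbation, as in \cite{LMY}, but this does not describe all maps in a neighborhood.

Several of our arguments build on earlier ideas. Lemma \ref{block} is a measure-theoretic form of Tsujii's transversality method \cite{Ts}. We combine it with Austin's weak Pinsker theorem \cite{Au} and a variant of Shields' almost block independence \cite{Sh}. The sets used in Section \ref{volume} are similar to the juliennes of Pugh and Shub, see \cite{BW}. On the torus we use the minimality theorem and holonomy estimates of \cite{RH,AU}, the conformal argument of \cite{AV}, and coupling of unstable leaves as in \cite{D}. The KAM step of \cite{RH,AU} is replaced by an elementary argument in Proposition \ref{integrable}, which is why $C^1$ smallness suffices.

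\vskip.2cm
\noindent{\bf Structure of the paper.} Section \ref{prelim} collects the background results. We prove Theorem \ref{crit} in Section \ref{Pcrit}, and Theorem \ref{onezero} with Corollary \ref{periodic} in Section \ref{Pone}. In Section \ref{Pmain} we treat the remaining perturbations of $L$ and obtain Theorem \ref{main}.

\section{Holonomies and very weak Bernoulli partitions}\label{prelim}

Throughout the paper $C$ and $c$ denote positive constants whose values may change, and $a\asymp b$ means that $c\le a/b\le C$.

Let $f$ be a dynamically coherent $C^2$ diffeomorphism satisfying \eqref{bunch}. We write $\w^*_r(x)$ for the ball of radius $r$ in a leaf. The foliations $\w^s$ and $\w^u$ are absolutely continuous with positive continuous Jacobians. The foliation $\w^u$ is uniformly $C^1$ inside the leaves of $\w^{cu}$, and its local holonomies between center leaves have derivatives that depend continuously on the points \cite{PSW,Sa}. The same holds for $\w^s$. For $y$ in $\w^s(x)$ or $\w^u(x)$ we denote this derivative by $H_{x,y}:\E^c(x)\to\E^c(y)$. We set
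$$
J_n(x)=|\det Df^n|_{\E^u(x)}|,
$$
and note that $\log J_1$ is H\"older continuous. We use the following form of the invariance principle.

\begin{theorem}[{\cite[Theorems C and D]{ASV}}]\label{ASV}
Suppose in addition that $f$ is volume-preserving and accessible.
\begin{enumerate}
\item If a measurable line field in $\E^c$ is invariant under stable and unstable holonomies between the points of a set of full volume, then it coincides almost everywhere with a continuous one.
\item If the center exponents are equal, then there is a continuous family of probability measures on the projective spaces of $\E^c(x)$ which is invariant under $Df$ and the holonomies.
\end{enumerate}
\end{theorem}

The next consequence is contained in the arguments of \cite[Section 8]{AV}.

\begin{lemma}\label{conf}
In case (2), suppose that $\dim\E^c=2$ and that at some periodic point the return map has a center eigenvalue $\lambda$ with $\lambda^2\notin\R$. Then $\E^c$ has a continuous conformal structure invariant under $Df$ and the holonomies.
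\end{lemma}

\begin{proof}
The return map preserves no set of one or two lines, so the measure at the periodic point has no atom of mass at least $1/2$. By accessibility the same holds at every point. On such measures the conformal barycenter \cite{DE} is defined, continuous, and equivariant, and it gives the conformal structure.
\end{proof}

Now let $T$ be an automorphism of $(X,\mu)$. We view a finite partition $P$ as a function with values in a finite alphabet, and for an interval $I$ we let $P_I$ be the join of $T^{-j}P$ over the integers $j\in I$. Let $\lambda_N$ be the distribution of $P_{[0,N)}$, and let $\lambda_N^x$ be its conditional distribution given $P_{(-\infty,0)}$. The $\bar d$ distance between two distributions on words is the minimum, over all couplings, of the expected proportion of places where the words differ. The partition $P$ is {\em very weak Bernoulli} if
$$
\inf_N\int\bar d(\lambda_N^x,\lambda_N)\,d\mu(x)=0 .
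$$
If an increasing sequence of such partitions generates the $\sigma$-algebra, then $T$ is Bernoulli \cite{Or}.

\begin{lemma}\label{ABI}
Suppose that for every $\eta>0$ there is $M$ such that, for all $k$, the measure $\lambda_{kM}$ is within $\eta$ in $\bar d$ of a product of $k$ measures on words of length $M$. Then $P$ is very weak Bernoulli.
\end{lemma}

\begin{proof}
Let $N=kM$ and let $\nu$ be the product measure. An optimal coupling gives a Markov kernel taking $\lambda_N$ to $\nu$. Let $\nu^x$ be the image of $\lambda^x_N$ under it. Then $\int\bar d(\lambda_N^x,\nu^x)\,d\mu\le\eta$, and the relative entropies satisfy
$$
\int D(\nu^x\|\nu)\,d\mu\le\int D(\lambda_N^x\|\lambda_N)\,d\mu=H(P_{[0,N)})-N\,\mathbf h(T,P)=o(k).
$$
Marton's inequality for product measures \cite{Ma} gives $\bar d(\nu^x,\nu)^2\le D(\nu^x\|\nu)/k$. Hence $\int\bar d(\lambda_N^x,\lambda_N)\,d\mu\le2\eta+o(1)$ as $k\to\infty$.
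\end{proof}

\begin{theorem}[Weak Pinsker property, \cite{Au}]\label{WP}
For every $h_0>0$, an ergodic automorphism is isomorphic to the product of a possibly trivial Bernoulli shift and an automorphism of entropy less than $h_0$.
\end{theorem}

\section{Proof of Theorem \ref{crit}}\label{Pcrit}

\subsection{Outline of the proof}
Consider a partition $Q$ determined by the past up to time $-n$, whose entropy is a small multiple of $n$. In Section \ref{bounded} we show that, up to a small error, the joint distribution of $Q$ and $\F$ has bounded density. In Section \ref{lowent} we deduce that processes of small entropy have almost independent long blocks. Theorem \ref{WP} then reduces an arbitrary partition to this case. We begin with a mixing property that has no rate.

\begin{lemma}\label{alpha}
The numbers
$$
\alpha(n)=\sup\{|\mu(B\cap B')-\mu(B)\mu(B')|:\ B\in\p_{-n},\ B'\in\F\}
$$
tend to $0$ as $n\to\infty$.
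\end{lemma}

\begin{proof}
By \eqref{transv} and the covering assumption, the restriction of $\hat\mu$ to $\p\otimes\p$ has an integrable density $\rho$ with respect to $\mu\times\mu$. For $g=\one_B-\mu(B)$ we have $\|\EE[g|\F]\|_2^2=\int (g\otimes g)\rho\,d(\mu\times\mu)$. We approximate $\rho$ in $L^1$ by finite sums of products $\phi\otimes\phi'$. It remains to note that $|\int g\phi\,d\mu|\le\|\EE[\phi|\p_{-n}]-\int\phi\,d\mu\|_1$, which does not depend on $B$ and tends to $0$.
\end{proof}

\subsection{Boundedness of the densities}\label{bounded}
It is important that the function $\Phi$ in the next lemma need not be $\p$-measurable, so that arbitrary cutoffs are allowed.

\begin{lemma}\label{block}
For every $\zeta>0$ there exist $m\in\N$, a set $G$ with $\mu(G)>1-\zeta$, and $C$ such that
$$
\|\EE[\Phi\one_G|\F]\|_2\le\tfrac1{16}\,\|\EE[\Phi\one_G|\F_{-m}]\|_2+C\|\Psi\|_1
$$
whenever $0\le\Phi\le\Psi$ and $\Psi$ is bounded and $\p$-measurable.
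\end{lemma}

\begin{proof}
Let $\zeta'=\zeta/1000$. We take finitely many products of transverse sets whose union has $\hat\mu$-measure greater than $1-\zeta'$. Let $\{A_i\}$ be the finite partition generated by their sides, and let $i(x)$ be the index of the element containing $x$. Call $(i,i')$ bad if $A_i$ and $A_{i'}$ are not transverse. This relation is symmetric, and $(i(x),i(x'))$ is bad with $\hat\mu$-probability less than $\zeta'$.

We choose $m$ and an $\F_{-m}$-measurable index function $j$ with $\mu(j\ne i)<\zeta'$. Let $b(x,x')$ be $1$ if $(j(x),j(x'))$ is bad and $0$ otherwise, so that $\int b\,d\hat\mu<3\zeta'$. Let $\bar b(x)$ be the $\hat\mu$-conditional expectation of $b$ given $x$. It is $\F_{-m}$-measurable, and the set
$$
G=\{x:\ j(x)=i(x),\ \ \bar b(x)\le2^{-8}\}
$$
has measure greater than $1-\zeta$. The function $\phi=\EE[\Phi\one_G|\F_{-m}]$ vanishes where $\bar b>2^{-8}$.

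We split the integral $\|\EE[\Phi\one_G|\F]\|_2^2=\int\Phi\one_G\otimes\Phi\one_G\,d\hat\mu$ according to the value of $b$. Since $b$ is a finite sum of products of $\F_{-m}$-measurable functions and $\F\subset\F_{-m}$, the part with $b=1$ equals
$$
\int b\;\phi\otimes\phi\,d\hat\mu\le\int b(x,x')\,\frac{\phi(x)^2+\phi(x')^2}2\,d\hat\mu=\int\bar b\,\phi^2\,d\mu\le2^{-8}\|\phi\|_2^2 .
$$
The part of $G\times G$ with $b=0$ is covered by transverse products $A_i\times A_{i'}$. It contributes at most $C\|\Psi\|_1^2$ by \eqref{transv}.
\end{proof}

\begin{proposition}\label{UI}
For every $\zeta>0$ there exist $\vartheta>0$ and $C_*$ with the following property. If $n\in\N$ and $Q$ is a finite $\p_{-n}$-measurable partition with $H(Q)\le\vartheta n$, then the functions $\psi_q=\mu(q|\F)/\mu(q)$ satisfy
$$
\sum_{q\in Q}\mu(q)\int(\psi_q-C_*)^+\,d\mu\le\zeta .
$$
\end{proposition}

\begin{proof}
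We take $m$ and $G$ from Lemma \ref{block} for $\zeta/4$, and set $w_l(x)=\one_G(T^{-lm}x)$. Let $\Omega$ be the set where $w_0+\dots+w_{k-1}\ge k/2$ for all $k\in\N$. By the maximal ergodic inequality, $\mu(\Omega)\ge1-\zeta/2$.

Let $\Psi=\one_q/\mu(q)$. For a binary word $w$ of length $k$, let $|w|$ be the number of its ones, let $\Omega_w\subset\Omega$ be the set where $w_0\dots w_{k-1}=w$, and put
$$
N(w)=\|\EE[\Psi\one_{\Omega_w}|\F_{-km}]\|_2,\qquad \Sigma_k=\sum_w16^{-|w|}N(w).
$$
The sum is over the words of length $k$ with $\Omega_w\ne\emptyset$. For these words $\sum 16^{-|w|}\le2^k4^{-k}=2^{-k}$, and so $\Sigma_k\le2^{-k}\|\Psi\|_2$. If $km\le n$, then $\Psi$ is $\p_{-km}$-measurable, and Lemma \ref{block} shifted by $T^{km}$ gives
$$
N(w)\le N(w0)+\tfrac1{16}N(w1)+C .
$$
Hence $\Sigma_k\le\Sigma_{k+1}+C2^{-k}$ for these $k$, and we obtain
$$
\|\EE[\Psi\one_\Omega|\F]\|_2=\Sigma_0\le2^{-n/m}\mu(q)^{-1/2}+2C .
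$$
If $\mu(q)\ge4^{-n/m}$, it follows that $\int(\psi_q-C_*)^+d\mu\le\mu(q\setminus\Omega)/\mu(q)+(1+2C)^2/C_*$. The other elements of $Q$ have total measure at most $mH(Q)/n\le m\vartheta$. So the sum in the statement is at most $\zeta/2+(1+2C)^2/C_*+m\vartheta$, and we choose $C_*$ and $\vartheta$ accordingly.
\end{proof}

\subsection{Processes of small entropy}\label{lowent}
We fix a finite partition $P$ as in the theorem. For a finite partition $Q$ and a $\sigma$-algebra or partition $\mathcal G$ we set
$$
\beta(Q,\mathcal G)=\sum_{q\in Q}\int|\mu(q|\mathcal G)-\mu(q)|\,d\mu .
$$
This quantity does not increase when either argument is made coarser.

\begin{proposition}\label{beta}
For every $\eta\in(0,1)$ there exists $h_0>0$ with the following property. If a partition $R$ is $P_{[-l,l]}$-measurable for some $l$ and $\mathbf h(T,R)<h_0$, then $\beta(R_{[-M,-\eta M)},\F)\le\eta$ for arbitrarily large $M$.
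\end{proposition}

\begin{proof}
We take $\vartheta$ and $C_*$ for $\zeta=\eta/8$, fix integers $r\ge(8C_*/\eta)^2$ and $K\ge(2r+1)/\eta$, and set $h_0=\vartheta/(2K^r)$. Let $n$ be large and $a_i=2nK^i$ for $0\le i\le r$. Then $H(R_I)\le\vartheta n$ for every interval $I$ with at most $a_r$ integers. Note that $T^{-j}R$ is measurable with respect to $\p_{j+l}$ and $\F_{j-l}$.

First we choose the scale. The partitions $Q_i=R_{[-a_i,-2n)}$ increase and are $\p_{-n}$-measurable. The functions
$$
\psi^{(i)}(x,y)=\mu(Q_i(x)|\F)(y)\,/\,\mu(Q_i(x)),
$$
where $Q_i(x)$ is the element containing $x$, form a martingale on $(X\times X,\mu\times\mu)$. By Proposition \ref{UI}, its last term is the sum of a function bounded by $C_*$ and one of $L^1$ norm at most $\zeta$. Orthogonality of martingale increments gives $i<r$ with $\|\psi^{(i+1)}-\psi^{(i)}\|_1\le C_*/\sqrt r+2\zeta$. We set $a=a_i$, $M=Ka$, and $Q=R_{[-M,-\eta M)}$. Since $Q_{i+1}$ refines $Q\vee Q_i$,
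$$
\sum_{q\in Q,\,z\in Q_i}\int|\mu(q\cap z|\F)-\mu(q|z)\,\mu(z|\F)|\,d\mu\le\|\psi^{(i+1)}-\psi^{(i)}\|_1 .
$$
Summing over $z$ inside the absolute value we get
\begin{equation}\label{beta1}
\beta(Q,\F)\le\beta(Q,Q_i)+C_*/\sqrt r+2\zeta .
\end{equation}

To estimate $\beta(Q,Q_i)$, we consider $Q'=R_{[-M,0)}$ and $Z_j=R_{[2ja,(2j+1)a)}$ for $1\le j\le r$. For $q\in Q'$ let
$$
W_{q,j}=\{\mu(q|Z_j)>\mu(q)\},\qquad g_q=\frac1r\sum_{j=1}^r\big(\one_{W_{q,j}}-\mu(W_{q,j})\big).
$$
Then $|g_q|\le1$, and $\|g_q\|_2^2\le1/r+\alpha(a-2l)\le2/r$ for large $n$ by Lemma \ref{alpha}. The partition $Q'$ is $\p_l$-measurable and $g_q$ is $\F_{l+n}$-measurable, so a shift of Proposition \ref{UI} yields
$$
\frac1r\sum_{j=1}^r\beta(Q',Z_j)=2\sum_{q\in Q'}\int_qg_q\,d\mu\le2C_*\sqrt{2/r}+2\zeta .
$$
Thus some $\beta(Q',Z_j)$ satisfies the same bound. We shift both intervals to the left by $(2j+1)a\le\eta M$. Then $Q'$ becomes a refinement of $Q$, and $Z_j$ becomes a refinement of $Q_i$. Together with \eqref{beta1} this gives $\beta(Q,\F)\le4C_*/\sqrt r+4\zeta\le\eta$.
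\end{proof}

\subsection{Reduction to small entropy}
We verify the assumption of Lemma \ref{ABI}. Let $\eta\in(0,1/2)$ and take $h_0$ from Proposition \ref{beta}. The factor generated by $P$ is mixing by Lemma \ref{alpha}. By Theorem \ref{WP} it is generated by a factor $\mathcal Y$ of entropy less than $h_0$ and an i.i.d.\ process $(S_t)$ independent of $\mathcal Y$. Hence there exist $l$, a finite $\mathcal Y$-measurable partition $\tilde R$, and a function $\Theta$ such that
$$
\tilde P=\Theta(\tilde R,S_{-l},\dots,S_l)\quad\text{satisfies}\quad\mu(\tilde P\ne P)<\eta .
$$
Increasing $l$, we find a $P_{[-l,l]}$-measurable $R$ so close to $\tilde R$ that $\mu(R\ne\tilde R)<\eta$ and $\mathbf h(T,R)<h_0$. Proposition \ref{beta} applies to $R$, and we take $M>l/\eta$ given by it.

For $0\le i<k$ let $B_i$ be the $R$-name on the interval $I_i=[iM+l,\,(i+1-\eta)M)$. The names $B_j$ with $j>i$ are $\F_{(i+1)M}$-measurable, so $\beta(B_i,(B_j)_{j>i})\le\eta$. We use maximal coupling successively for $i=k-1,\dots,0$. It produces, on an extension of $X$, independent words $B_i'$ such that $B_i'\ne B_i$ with probability at most $\eta$.

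We keep only the joint distribution of the $\tilde R$-process and the words $B_i'$, and adjoin an independent copy of $(S_t)$. Applying $\Theta$ to $\tilde R$ and $S$ gives a process distributed as the $\tilde P$-process. We form a second word of length $kM$ by using $B_i'$ in place of $\tilde R$ at the times in $I_i$, and writing a fixed symbol at all other times. Its $k$ blocks of length $M$ are independent. The expected proportion of places where the two words differ is at most $4\eta$. So $\lambda_{kM}$ is within $5\eta$ of a product measure, and Theorem \ref{crit} follows. \qed

\section{Proofs of Theorem \ref{onezero} and Corollary \ref{periodic}}\label{Pone}

\subsection{Outline of the proof}
We denote the invariant volume by $\mu$. By \cite{BW}, $f$ has the Kolmogorov property. If both center exponents are nonzero, then $f$ is Bernoulli by \cite{Pe}. Otherwise, passing to $f^{-1}$ if necessary, we assume that one of them is positive and the other is zero. Let $\E^+(x)\subset\E^c(x)$ be the Oseledets line of the positive exponent, and let $\w^+(x)$ be the Pesin unstable manifold, tangent to $\E^u\oplus\E^+$. It lies in $\w^{cu}(x)$ and is subfoliated by $\w^u$. The Pesin stable manifolds are the leaves of $\w^s$.

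We fix $\rho_0>0$ much smaller than the scale of the local product structure. Let $P$ be a finite partition with piecewise smooth boundaries and sufficiently small diameter. We take the partitions of \cite{LS}, \cite[Lemma 3.1.1]{LY} subordinate to $\w^+$ and $\w^s$, and refine them by $P_{(-\infty,0]}$ and $P_{[0,\infty)}$ respectively. By the Borel--Cantelli lemma the resulting partitions $\xi^+$ and $\xi^s$ are still subordinate: the element of almost every point lies in its leaf and contains a neighborhood of the point there. The elements of $\xi^s$ have diameter at most $\rho_0$ in the leaves. The conditional measures $\mu_x^+$ and $\mu_x^s$ are restrictions of leaf volumes with positive continuous densities \cite{LY}.

Let $\p$ and $\F$ be the $\sigma$-algebras of $\xi^+$ and $\xi^s$. By construction they have the monotonicity and generation properties of Theorem \ref{crit}, and $P$ is measurable with respect to both. The sets in $\bigcap\p_n$ are saturated by $\w^+$ modulo zero. They belong to the Pinsker algebra by \cite[Theorem B]{LY}, and so are trivial. Since $P$ can be taken arbitrarily fine, it remains to verify the covering assumption.

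Projection along $\w^s$ takes local Pesin unstable manifolds to hypersurfaces in a leaf of $\w^{cu}$. We first show that two typical points of a stable leaf give hypersurfaces that cross. For smooth foliations this would imply \eqref{transv} at once. In our case the projection is only H\"older across the center leaves and $\w^c$ may fail to be absolutely continuous. This difficulty is resolved by Lemma \ref{graph}.

\subsection{The direction $\E^+$ along the stable leaves}

\begin{lemma}\label{cross}
$H_{y',y}\,\E^+(y')\ne\E^+(y)$ for $\hat\mu$-almost every $(y,y')$.
\end{lemma}

\begin{proof}
Call two points of a stable leaf equivalent if the holonomy identifies their lines $\E^+$. This relation is $f$-invariant. Let $p(x)$ be the $\mu^s_x$-measure of the class of $x$. Then $p(f^{-n}x)$ is the conditional measure of this class in the element of $f^n\xi^s$ containing $x$. An element of $\xi^s$ contains at most countably many classes of positive measure, and the partitions $f^n\xi^s$ increase to the partition into points. By martingale convergence, $p(f^{-n}x)\to1$ for almost every $x$ with $p(x)>0$. By ergodicity, either $p=0$ almost everywhere, which is the claim, or $p=1$ almost everywhere.

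In the second case $\E^+$ is invariant under stable holonomies on a set of full volume, since the elements of $f^{-n}\xi^s$ exhaust the stable leaves. It is also invariant under unstable holonomies, because they preserve the backward growth rate of vectors. By Theorem \ref{ASV}(1), $\E^+$ coincides almost everywhere with a continuous line field. This field is $Df$-invariant, contrary to the assumption.
\end{proof}

\subsection{Volume estimates in a center-unstable leaf}\label{volume}
We write $d$ and $m$ for the distance and volume in the leaves of $\w^{cu}$, and $m^u$ for the volume in unstable leaves. Let $u=\dim\E^u$, let $\omega$ be the volume of the unit ball in $\R^u$, and set
$$
r_j=e^{-1.2\,\e j},\quad\delta_j=e^{-4.5\,\e j},\quad v_j(z)=\frac{\omega\,r_j^u}{J_j(z)},\quad B_j(z)=\{z':d(f^jz,f^jz')\le r_j\}.
$$
We write $a\approx b$ if $a/b=1+O(e^{-cj})$. Since $f^{-n}$ expands the distance $d$ at most by the factor $Ce^{\e n}$,
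\begin{equation}\label{back}
d(f^jz,f^jz')=O(r_j)\ \ \Longrightarrow\ \ d(f^iz,f^iz')=O\big(\min\{r_i,\,e^{-0.2\,\e j}\}\big)\ \text{ for }0\le i\le j .
\end{equation}
For such points $v_j(z')\approx v_j(z)$, as $\log J_1$ is H\"older. In particular, for bounded $t$ the disc $f^{-j}\w^u_{tr_j}(f^jz)$ has volume $\approx t^uv_j(z)$. We will also use that if two orbits stay close up to time $j$, then $f^j$ takes the local product $\w^u_{loc}(z')\cap\w^{cs}_{loc}(z)$ to the local product of the images.

We consider the metric
$$
d_k(z,z')=\max\{\,d(z,z')/\delta_k,\ d(f^kz,f^kz')/r_k\,\}.
$$
We have $e^{\e k}\delta_k=o(r_k)$ and $e^{-10\e k}=o(\delta_k)$. So for large $k$ a $d_k$-ball of a fixed radius centered at $z$ lies between two sets of the form
$$
\bigcup\big\{f^{-k}\w^u_{tr_k}(f^kw):\ w\in\w^c_{t\delta_k}(z)\big\},
$$
with values of $t$ independent of $k$ and $z$. As $\w^u$ is $C^1$ in the leaf, such a ball has volume
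\begin{equation}\label{ball}
\asymp\delta_k^2\,v_k(z).
\end{equation}

The next lemma says that a set which resembles a H\"older graph over an unstable disc has bounded unstable volume.

\begin{lemma}\label{graph}
Let $Y$ be a closed disc in a leaf of $\w^{cu}$ and let $C_0>0$. Let $k$ be a large power of $2$, and let $\Gamma\subset Y$ be $1$-separated with respect to $d_k$. Suppose that
\begin{equation}\label{thin}
\diam(\Gamma\cap B_j(w))\le C_0\,\delta_j\quad\text{for all }w\text{ and all }j\le k .
\end{equation}
Then $\sum_{z\in\Gamma}v_k(z)\le C$, where $C$ does not depend on $k$ and $\Gamma$.
\end{lemma}

\begin{proof}
Let $\nu$ be the measure on $\Gamma$ with weights $v_k(z)$, and let $M_j=\sup_w\nu(B_j(w))/v_j(w)$. By \eqref{thin} and \eqref{ball}, the sets $\Gamma\cap B_k(w)$ have bounded cardinality, so $M_k\le C$. We will show that
\begin{equation}\label{Mj}
M_j\le(1+Ce^{-cj})\,M_{2j}\quad\text{for }j_0\le j\le k/2,
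\end{equation}
where $j_0$ is a power of $2$ independent of $k$ and $\Gamma$. This gives $M_{j_0}\le C$, and the lemma follows since finitely many sets $B_{j_0}(w)$ cover $Y$.

We fix $w$ and $z_0\in\Gamma\cap B_j(w)$. For $z\in\Gamma\cap B_j(w)$ let $\hat z=\w^c_{loc}(z)\cap\w^u_{loc}(z_0)$. By \eqref{thin} the center distance from $z$ to $\hat z$ is at most $C\delta_j$. Hence for $i\le2j$
$$
d(f^iz,f^i\hat z)\le Ce^{2\e j}\delta_j=t_jr_{2j},\quad\text{where }t_j=Ce^{-0.1\,\e j}.
$$
Let $D_z=f^{-2j}\,\w^u_{(1-t_j)r_{2j}}(f^{2j}\hat z)$, and let $D$ be the union of these discs. For $w'\in D_z$ we have $z\in B_{2j}(w')$ and $m^u(D_z)\approx v_{2j}(w')$. Therefore
$$
\nu(B_j(w))\approx\sum_z\nu(z)\int_{D_z}\frac{dm^u(w')}{v_{2j}(w')}\le\int_D\frac{\nu(B_{2j}(w'))}{v_{2j}(w')}\,dm^u(w')\le M_{2j}\,m^u(D).
$$
The set $f^jD$ lies in the single plaque $\w^u_{loc}(f^jz_0)$, and also in the ball of radius $r_j+r_{2j}\approx r_j$ centered at $f^jw$. Since $J_j\approx J_j(w)$ on $D$, we get $m^u(D)\le(1+Ce^{-cj})\,v_j(w)$. This proves \eqref{Mj}.
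\end{proof}

\subsection{Transversality}
By Pesin theory and Lusin's theorem, there is an increasing sequence of compact sets $\Lambda$, with union of full volume, each of which has the following properties for some $\rho>0$ and $C$. For $x\in\Lambda$ the disc $\w^+_\rho(x)$ depends continuously on $x$ in $C^1$ topology and is contained in $\xi^+(x)$. The density of $\mu_x^+$ on it lies between $C^{-1}$ and $C$, and the density of $\mu^s_x$ is at most $C$. By Lemma \ref{cross} and the Lindel\"of property, the next proposition gives the covering required in Theorem \ref{crit}.

\begin{proposition}
Let $y,y'\in\Lambda$ with $y'\in\xi^s(y)$ and $H_{y',y}\,\E^+(y')\ne\E^+(y)$. Then for small $r$ the sets $A=\Lambda\cap B(y,r)$ and $A'=\Lambda\cap B(y',r)$ are transverse.
\end{proposition}

\begin{proof}
Let $Y$ be a small closed disc in $\w^{cu}(y)$ centered at $y$, and let $\pi$ be the projection to $Y$ along local stable leaves. In a chart at $y$ we fix closed double cones $\mathcal C$ and $\mathcal C'$ around the two lines in the statement, with $\mathcal C\cap\mathcal C'=\{0\}$. For $x\in A\cup A'$ let $\Sigma_x=\w_r^+(x)$, and let $\sigma_x$ be the image under $\pi$ of the volume on $\Sigma_x$.

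\vskip.1cm
{\em The shape of $\pi\Sigma_x$.} Let $x\in A$ and $p,q\in\Sigma_x$, and put $\hat q=\w^u_{loc}(q)\cap\w^c_{loc}(p)$. The points $p$ and $\hat q$ are joined by a short arc of the $C^1$ curve $\w^+_\rho(x)\cap\w^c_{loc}(p)$. The map $\pi$ is a $C^1$ diffeomorphism between center plaques, with continuously varying derivative. So for small $r$
\begin{equation}\label{cone}
\pi\hat q-\pi p\in\mathcal C .
\end{equation}
We claim that, for large $j$,
\begin{equation}\label{hold}
d(f^j\pi p,f^j\pi q)=O(r_j)\ \ \Longrightarrow\ \ f^j\hat q\in\w^u_{Cr_j}(f^jq)\ \text{ and }\ d(\pi q,\pi\hat q)\le C\delta_j .
\end{equation}
Indeed, the map $f^i\pi f^{-i}$ moves the points under consideration by at most $2\rho_0e^{-10\e i}$. By \eqref{back} the orbits of $p$ and $q$ stay close up to time $j$, and at that time they are $O(r_j)$ apart. This gives the first assertion. Consequently, for $i=\lfloor j/2\rfloor$ the points $f^iq$ and $f^i\hat q$ are joined by an unstable arc of length $O(e^{-5\e j})$. Its image under $f^i\pi f^{-i}$ is a path of diameter $O(e^{-5\e j})$ in a leaf of $\w^{cu}$, so it lies in one plaque. Thus $d(f^i\pi q,f^i\pi\hat q)=O(e^{-5\e j})$, and applying $f^{-i}$ gives the second assertion. For $x\in A'$ the same statements hold with the cone $\mathcal C'$.

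\vskip.1cm
{\em Two hypersurfaces.} Let $k$ be a large power of $2$. We take a maximal $1$-separated set for $d_k$ in $Y$ and the corresponding Voronoi partition into Borel cells $I_z$. Away from the boundary of $Y$, the cell $I_z$ contains the open $d_k$-ball of radius $1/2$ centered at $z$ and lies in the ball of radius $1$. For measures on $Y$ we set
$$
\langle\sigma,\sigma'\rangle_k=\sum_z\sigma(I_z)\,\sigma'(I_z)\,/\,m(I_z).
$$
We will prove that
\begin{equation}\label{energy}
\langle\sigma_x,\sigma_{x'}\rangle_k\le C\quad\text{uniformly in }k,\ x\in A,\ x'\in A' .
\end{equation}

Fix $p\in\Sigma_x\cap\pi^{-1}I_z$ and let $q$ range over this set. By \eqref{hold} with $j=k$, the point $\hat q$ stays in an arc of length $C\delta_k$, and $q$ lies in the disc $f^{-k}\w^u_{Cr_k}(f^k\hat q)$. This disc has volume at most $Cv_k(z)$, because $J_k(q)\asymp J_k(\pi q)\asymp J_k(z)$. Hence $\sigma_x(I_z)\le C\delta_kv_k(z)$, and similarly for $\sigma_{x'}$. By \eqref{ball},
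$$
\langle\sigma_x,\sigma_{x'}\rangle_k\le C\sum_{z\in\Gamma}v_k(z),
$$
where $\Gamma$ is the set of those $z$ for which $I_z$ meets both $\pi\Sigma_x$ and $\pi\Sigma_{x'}$.

It remains to check \eqref{thin}, and we may assume that $j$ is large. Let $z,z'\in\Gamma\cap B_j(w)$, and choose $p,q\in\Sigma_x$ with $\pi p\in I_z$ and $\pi q\in I_{z'}$. By \eqref{back} we have $d(f^j\pi p,f^j\pi q)=O(r_j)$. So \eqref{cone} and \eqref{hold} show that $z'-z$ is within $C\delta_j$ of $\mathcal C$. In the same way it is within $C\delta_j$ of $\mathcal C'$, and hence $|z'-z|\le C\delta_j$. Now \eqref{energy} follows from Lemma \ref{graph}.

\vskip.1cm
{\em Superposition.} In an element of $\xi^+$ we take a maximal subset $\{x_i\}$ of $A$ which is $r$-separated in the leaf. The discs $\w^+_{r/2}(x_i)$ are disjoint and have conditional measure at least $c$, so their number is bounded. Thus $\pi_*(\one_A\mu^+_x)$ is at most $C$ times a sum of boundedly many measures $\sigma_{x_i}$, and similarly for $A'$.

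Let $\Psi,\Psi'\ge0$ be integrable and $\p$-measurable. Let $\psi$ and $\psi'$ be the densities of $\pi_*(\Psi\one_A\mu)$ and $\pi_*(\Psi'\one_{A'}\mu)$ with respect to $m$. Since $\Psi\one_A\mu=\int\Psi(x)\,\one_A\mu_x^+\,d\mu(x)$, the estimate \eqref{energy} gives $\langle\psi m,\psi'm\rangle_k\le C\|\Psi\|_1\|\Psi'\|_1$. The diameters of the cells tend to zero, so the cell averages of $\psi$ and $\psi'$ converge in $L^1$. Fatou's lemma along a subsequence yields
$$
\int\psi\psi'\,dm\le C\|\Psi\|_1\|\Psi'\|_1 .
$$
Finally, absolute continuity of $\w^s$ and the bound on the density of $\mu^s_x$ imply that $\EE[\Psi'\one_{A'}|\F]\le C\,\psi'\circ\pi$ almost everywhere on $A$. Hence
$$
\int_{A\times A'}\Psi\otimes\Psi'\,d\hat\mu=\int_A\Psi\;\EE[\Psi'\one_{A'}|\F]\,d\mu\le C\int\psi\psi'\,dm,
$$
which proves \eqref{transv}.
\end{proof}

This completes the proof of Theorem \ref{onezero}.

\subsection{Proof of Corollary \ref{periodic}}
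The first periodic point excludes invariant line fields. If both center exponents were zero, Lemma \ref{conf} would give a continuous invariant conformal structure, which the second point excludes. So Theorem \ref{onezero} applies. \qed

\section{Proof of Theorem \ref{main}}\label{Pmain}

\subsection{Outline of the proof}
A diffeomorphism $f$ which is $C^1$ close to $L$ satisfies \eqref{bunch} and is dynamically coherent \cite{HPS}. It has a fixed point near $0$, and after conjugating by a translation we assume that $f(0)=0$. The center eigenvalues at $0$ are close to those of $L$, so their squares are not real. In particular, $\E^c$ has no continuous invariant line field, and Theorem \ref{onezero} applies if $f$ is accessible and has a nonzero center exponent. In Sections \ref{dich} and \ref{flat} we show that in all other cases the center leaves are the orbits of an action of $E^c$ on which $f$ acts isometrically. In Section \ref{coupling} we prove the Bernoulli property for such $f$.

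We use a Euclidean norm for which the splitting $E^s\oplus E^c\oplus E^u$ is orthogonal, $L|_{E^c}$ is a rotation, and $L|_{E^s}$ and $L^{-1}|_{E^u}$ are contractions. We write $v=v^s+v^c+v^u$, and keep the notation $f$ for the lift to $\R^d$ fixing $0$. The following description is standard, see \cite{RH} and \cite[Section 5]{GKS}. The lifted leaves of $\w^*$ are graphs over $E^*$ with small slopes. The maps
$$
h_u(x)=\lim_{j\to\infty}L^{-j}(f^jx)^u,\qquad h_s(x)=\lim_{j\to\infty}L^{j}(f^{-j}x)^s
$$
semi-conjugate $f$ to $L$, and differ from $x^u$ and $x^s$ by continuous periodic functions. The fibers of $h_u$ are the leaves of $\w^{cs}$, and $h_u$ maps each unstable leaf homeomorphically onto $E^u$. The symmetric statements hold for $h_s$. So the center leaves are the fibers of $(h_s,h_u)$.

For $b\in E^u$ let $U_bx$ be the point of $\w^u(x)$ with $h_u(U_bx)=h_u(x)+b$, and define $S_a$ for $a\in E^s$ similarly. These are continuous actions which commute with integer translations, restrict to the holonomies between center leaves, and satisfy
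$$
fU_b=U_{Lb}f,\qquad fS_a=S_{La}f .
$$
There is $\theta>0$ depending only on $L$ such that the following holds for any given $\kappa>0$, once $f$ is sufficiently $C^1$ close to $L$. The function $\log J_1$ is $\theta$-H\"older and within $\kappa$ of $\log J$, where $J=|\det L|_{E^u}|$, and
\begin{equation}\label{est}
\begin{gathered}
|(U_bx-x)^c|\le C\log(2+|b|),\qquad \operatorname{Lip}(U_b|_{\w^c(x)})\le C(1+|b|)^{\kappa/2},\\
|U_bx-x|\le C|b|^\theta\ \text{ for }|b|\le1,
\end{gathered}
\end{equation}
with the same bounds for $S_a$. To obtain \eqref{est}, write $U_b=f^{j}U_{L^{-j}b}f^{-j}$ with $|L^{-j}b|\asymp1$. Each iterate changes the length of the center component of a difference of two points by a bounded amount. It distorts center distances by a factor close to $1$, and it expands unstable distances uniformly. Constants $C$ may depend on $f$. The number $\kappa$ will be chosen in terms of $L$ only.

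Let $G$ be the group generated by all $S_a$, $U_b$, and integer translations. Then $f$ is accessible if and only if $G$ is transitive on $\R^d$. We identify $W=\w^c(0)$ with $E^c$ by the projection, and denote by $G_0$ the stabilizer of $W$ in $G$.

\subsection{Accessibility and joint integrability}\label{dich}
We use the following minimality theorem, proved in \cite[Section 4]{RH} for totally irreducible $L$ and in \cite[Theorem 3]{AU} in general.

\vskip.15cm
\noindent{\it Let $L$ be ergodic with $\dim E^c=2$, and let $f$ be a volume-preserving $C^2$ diffeomorphism sufficiently $C^1$ close to $L$. Then $\T^d$ is the only nonempty closed $f$-invariant set saturated by $\w^s$ and $\w^u$.}
\vskip.15cm

The resulting alternative is also due to these authors. We include a short derivation to show that $C^1$ smallness suffices.

\begin{lemma}\label{alt}
Either $f$ is accessible, or all $S_a$ commute with all $U_b$.
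\end{lemma}

\begin{proof}
Let $G_1$ consist of the products $S_{a_1}U_{b_1}\cdots S_{a_k}U_{b_k}$ with $\sum a_i=0$ and $\sum b_i=0$. This group preserves each center leaf and is normalized by $G$ and $f$. If it fixes $0$, then the minimality theorem applied to its set of fixed points shows that it is trivial. This is the second alternative.

Otherwise, scaling the vectors $a_i$ and $b_i$ gives a path $g_t$ in $G_1$ which starts at the identity and whose endpoint moves $0$. We restart it at the last time $t_0$ with $g_{t_0}(0)=0$ and multiply it on the right by $g_{t_0}^{-1}$. For small $r$ we stop it when $|g_t(0)|$ first equals $r$, and reparametrize it by $[0,1]$. As $r\to0$, these maps of $W$ tend to the identity in $C^1$ topology near $0$. We extend the path to $t\in\R$ by $g_{t+1}=g_tg_1$, and put $v=g_1(0)$. For fixed $K$ and small $r$,
$$
g_s\circ fg_tf^{-1}(0)=s\,v+t\,D_0f(v)+O(r)\quad\text{for }|s|,|t|\le K,
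$$
where the implied constant does not depend on $K$. Since $D_0f|_{\E^c}$ has no real eigenvalues, the linear term has norm at least $cKr$ on the boundary of the square. For large $K$, a degree argument shows that the $G_1$-orbit of $0$ contains a neighborhood of $0$ in $W$. Hence the $G$-orbit of $0$ is open in $\R^d$. Its complement is empty by the minimality theorem.
\end{proof}

\subsection{Translations along the center}\label{flat}
Let $q$ be the minimal polynomial over $\mathbb Q$ of the center eigenvalues of $L$. It is a simple factor of the characteristic polynomial, of degree $k\ge4$. We set
$$
V=\ker q(L)=V^s\oplus E^c\oplus V^u,\qquad \Gamma=V\cap\Z^d .
$$
Since $L|_V$ is irreducible, the sum of $\Gamma$ and any nonzero invariant subspace of $V$ is dense in $V$. So $\Gamma$ projects densely to $E^c$ and to $V^s\oplus V^u$. For $0\ne n\in\Gamma$ the vectors $n,Ln,\dots,L^{k-1}n$ are independent. Their determinant is bounded away from zero, and it is a constant multiple of the product of the coordinates of $n$ in an eigenbasis. This gives
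\begin{equation}\label{dioph}
|n^c|\ge c\,|n|^{-\sigma},\quad\text{where }\sigma=(k-2)/2\ge1 .
\end{equation}

For $n\in\Z^d$ we define $T_n(x)=U_{-n^u}S_{-n^s}(x+n)$. These maps preserve each center leaf, and $fT_n=T_{Ln}f$. We say that $f$ has {\em flat center} if there is a continuous action $\tau$ of $E^c$ on $\R^d$ which commutes with $G$, and the following conditions hold.
\begin{itemize}
\item[(F1)] The maps $v\mapsto\tau_vx$ are homeomorphisms onto $\w^c(x)$. They and their inverses are $\frac12$-H\"older at distances at most $1$, uniformly in $x$.
\item[(F2)] $\tau_{n^c}=T_n$ for all $n\in\Gamma$.
\item[(F3)] $S_aU_b=U_bS_a$ for all $a\in E^s$ and $b\in V^u$.
\end{itemize}
By (F2) and density, in this case $f\tau_v=\tau_{Lv}f$ for all $v\in E^c$.

Every point of $\R^d$ is uniquely and continuously represented as $U_bS_ay$ with $y\in W$. Therefore a continuous action on $W$ commuting with $G_0$ extends to one on $\R^d$ commuting with $G$, by the formula $\tau_v(U_bS_ay)=U_bS_a\tau_vy$.

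\begin{proposition}\label{integrable}
If all $S_a$ commute with all $U_b$ and $\kappa\le1/24$, then $f$ has flat center.
\end{proposition}

\begin{proof}
The group $G$ is abelian, so the maps $T_n$ form an action of $\Gamma$ on $W=E^c$. By \eqref{est},
\begin{equation}\label{Tn}
|T_ny-y-n^c|\le C\log(2+|n|),\qquad\operatorname{Lip}(T_n)\le C(1+|n|)^\kappa .
\end{equation}
We will construct a homeomorphism $\varphi:W\to E^c$ with $\varphi\circ T_n=\varphi+n^c$, such that $\varphi$ and $\varphi^{-1}$ are locally $\frac12$-H\"older. Then $\tau_v=\varphi^{-1}(\varphi+v)$ commutes with $G_0$ by density, and its extension satisfies (F1)--(F3). The uniformity in (F1) comes from periodicity.

First we show that the orbit of $0$ is dense at a polynomial rate. Let $\rho$ be small and $R=\rho^{-1/\sigma}\le\rho^{-1}$. There are at least $cR^k$ elements $n\in\Gamma$ with $|n|\le R$, and the points $T_n0$ lie in a disc of radius $CR$. Two of them are at distance at most $CR^{1-k/2}=C\rho$. Taking the difference and using \eqref{dioph} and \eqref{Tn}, we obtain $n\in\Gamma$ with
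$$
|n|\le2R,\qquad|T_n0|\le C\rho^{1-\kappa},\qquad c\rho\le|n^c|\le C\log R .
$$
Also $|T_{Ln}0|=|f(T_n0)|\le C\rho^{1-\kappa}$. The group $\Gamma'=\Z n+\Z Ln$ projects to a planar lattice of a fixed shape and of mesh $|n^c|$. Its elements $m$ with $|m^c|\le3R$ satisfy $|m|\le C\rho^{-3}$. So for two adjacent such elements the points $T_m0$ are at distance at most $C\rho^{1-4\kappa}$. The piecewise linear extension of the map $m^c\mapsto T_m0$ moves the points of $B(0,2R)$ by at most $C\log R$, and so the image of this disc contains $B(0,R)$. Thus for every $y\in B(0,R)$ there is $m=m(y)\in\Gamma'$ with
\begin{equation}\label{dense}
|m|\le C\rho^{-3},\qquad|y-T_m0|\le C\rho^{1-4\kappa}.
\end{equation}

Next we average. We identify $\Gamma$ with $\Z^k$ and set
$$
\varphi_N(y)=N^{-k}\sum_{n\in[0,N)^k}(T_ny-T_n0).
$$
By \eqref{Tn}, $\operatorname{Lip}(\varphi_N)\le CN^\kappa$. For $|m|\le N$ all but $O(|m|N^{k-1})$ terms cancel in the difference below, and
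\begin{equation}\label{equiv}
|\varphi_N(T_my)-\varphi_N(y)-m^c|\le C\,|m|\,N^{-1}\log N .
\end{equation}
Let $N$ be a large power of $2$ and $\rho=N^{-1/4}$. Since $\varphi_N(0)=0$, the estimates \eqref{dense} and \eqref{equiv} show that $\varphi_N(y)$ and $\varphi_{2N}(y)$ are within $C\rho^{1-8\kappa}$ of $m(y)^c$ for $y\in B(0,R)$. Hence the maps $\varphi_{2^j}$ converge locally uniformly to a map $\varphi$. It satisfies $\varphi\circ T_m=\varphi+m^c$, and on $B(0,R)$
$$
|\varphi(y)-\varphi_N(y)|+|\varphi(y)-m(y)^c|\le C\rho^{1-8\kappa}.
$$

Let $y,y'\in B(0,R)$. If $|y-y'|\le\rho$, it follows that $|\varphi(y)-\varphi(y')|\le C\rho^{1-8\kappa}$. Conversely, suppose that $|\varphi(y)-\varphi(y')|\le\rho$. The mesh of the lattice is at least $c\rho$, so $m(y)$ and $m(y')$ are joined in it by at most $C\rho^{-8\kappa}$ steps. Therefore $|y-y'|\le C\rho^{1-12\kappa}$. As $\rho$ runs over a geometric sequence and $R\to\infty$, the map $\varphi$ is injective and the H\"older estimates hold. The image of $\varphi$ is open by invariance of domain. It is invariant under a dense group of translations, so it equals $E^c$.
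\end{proof}

For totally irreducible $L$ the next case is excluded in \cite[Theorem 8.1]{AV}, and the first half of the proof follows that paper. For reducible $L$ we have to allow it.

\begin{proposition}\label{conformal}
If $f$ is accessible and both center exponents are zero, then $f$ has flat center.
\end{proposition}

\begin{proof}
Lemma \ref{conf} gives a $G_0$-invariant conformal structure on $W=E^c$ of bounded eccentricity. By the measurable Riemann mapping theorem, a quasiconformal homeomorphism $\varphi:W\to\C$ takes it to the standard one. We refer to \cite{AIM} for this and the other properties of quasiconformal maps used here. By \eqref{est}, each $g\in G_0$ moves points by a bounded distance. In particular it preserves orientation, so $\varphi g\varphi^{-1}$ is complex affine. Since $\varphi$ is quasisymmetric, $|\varphi(gy)-\varphi(y)|=o(|\varphi(y)|)$ as $y\to\infty$. Thus $\varphi g\varphi^{-1}$ is a translation.

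The group $G_0$ acts transitively on $W$ by $C^1$ diffeomorphisms. The map $\varphi$ has an invertible derivative almost everywhere, and hence everywhere. This derivative is of Baire class one, so it is continuous at some point, and hence at all points. Let $\hat\tau$ be the extension to $\R^d$ of the action of $\C$ on $W$ by the maps $\varphi^{-1}(\varphi+w)$. It is generated by a continuous periodic frame of $\E^c$. Therefore its orbit maps are uniformly bi-Lipschitz, and
\begin{equation}\label{bilip}
|(\hat\tau_wx-x)^c|\asymp|w| .
\end{equation}

We define $\Delta(x;a,b)\in\C$ by $S_aU_bx=\hat\tau_{\Delta}U_bS_ax$. As a function of $x$ it is continuous, periodic, and constant on center leaves. Since $\Gamma$ projects densely to $V^s\oplus V^u$, it is invariant under $U_{b'}$ and $S_{a'}$ for $b'\in V^u$ and $a'\in V^s$. It follows that $\Delta(x;a,jb)=j\Delta(x;a,b)$ for $b\in V^u$ and $j\in\N$. The left side is $O(\log j)$ by \eqref{est} and \eqref{bilip}, so $\Delta(x;a,b)=0$. This proves (F3). In the same way, $S_a$ with $a\in V^s$ commutes with all $U_b$.

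Thus for $n\in\Gamma$ the map $T_n$ commutes with $G$. It is a translation on $W$, so $T_n=\hat\tau_{\ell(n)}$ on $\R^d$. The map $\ell:\Gamma\to\C$ is a homomorphism, and we extend it linearly to $V$. Applying \eqref{est} and \eqref{bilip} to large multiples of $n$, we see that $|\ell(n)|\asymp|n^c|$. Hence $\ell$ vanishes on $V^s\oplus V^u$ and is an isomorphism on $E^c$. The action $\tau_v=\hat\tau_{\ell(v)}$ satisfies (F1) and (F2).
\end{proof}

\subsection{Coupling of unstable leaves}\label{coupling}
In view of Theorem \ref{onezero}, Lemma \ref{alt}, and Propositions \ref{integrable} and \ref{conformal}, it remains to prove the following statement.

\begin{proposition}\label{flatB}
If $f$ has flat center and $\kappa$ is sufficiently small, depending only on $L$, then $f$ is Bernoulli.
\end{proposition}

We will bring two unstable leaves $\delta$-close in time $O(\log1/\delta)$, with probability $\delta^{O(\kappa)}$. After that they can be kept together for time $\delta^{-c}$, with $c$ independent of $\kappa$. So for small $\kappa$ they are together most of the time.

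We view $S$, $U$, and $\tau$ as actions on $\T^d$, with the metric truncated so that $\dist\le1$. We say that $z'$ is {\em $\delta$-close} to $z$ if $z'=S_a\tau_vz$ with $|a|,|v|\le\delta$.

\begin{lemma}\label{approach}
There is $N_0$ depending only on $L$ with the following property. For small $\delta$ and any $x,x'\in\T^d$ there is a Lebesgue measure preserving bijection $\Theta$ of $E^u$ such that, for all $t$, we have $|\Theta(t)-t|\le\delta^{-N_0}$ and $U_{\Theta(t)}x'$ is $\delta$-close to $U_tx$.
\end{lemma}

\begin{proof}
An ergodic toral automorphism is exponentially mixing on H\"older functions \cite{Li}. So for some $j=O(\log1/\delta)$ the set $L^jB(0,\delta/4)$ meets every ball of radius $\delta/4$ in the torus. Hence each $w\in\R^d$ can be written, in a Borel way, as
\begin{equation}\label{decomp}
w=n+a+v+b,\qquad|a|,|v|\le\delta/2,\quad|b|\le\delta^{-N_0}/2,
\end{equation}
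with $n\in\Z^d$, $a\in E^s$, $v\in E^c$, and $b\in E^u$. The same argument on $V/\Gamma$ shows that for $w\in V$ all four terms can be taken in $V$.

We lift $x$ and $x'$ and apply \eqref{decomp} to $(h_s+h_u)(x')-(h_s+h_u)(x)$. Then $U_{t-b}(x'-n)$ and $S_aU_tx$ lie on the same center leaf, so
$$
U_{t-b}(x'-n)=\tau_{w(t)}S_aU_tx
$$
for a Borel function $w:E^u\to E^c$. By (F3) it is constant on the cosets of $V^u$. We decompose $w(t)=n_1+a_1+v_1+b_1$ in $V$ as in \eqref{decomp}. By (F2), $\tau_{w(t)-v_1}=U_{b_1}S_{a_1}$ on the torus. Therefore $U_{t-b-b_1}x'=S_{a+a_1}\tau_{v_1}U_tx$ in $\T^d$. The map $\Theta(t)=t-b-b_1(t)$ translates each coset of $V^u$ within itself and then shifts by $-b$, so it is a measure-preserving bijection.
\end{proof}

\begin{lemma}\label{stay}
There is $\theta_1>0$ depending only on $L$ such that, for every $R$ and small $\delta$, if $z'$ is $\delta$-close to $z$, then
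$$
\dist(f^jU_sz,f^jU_sz')\le C_R\,\delta^{\theta_1}\quad\text{for all }|s|\le R\text{ and }j\ge0 .
$$
\end{lemma}

\begin{proof}
We lift the points so that $z'=S_a\tau_vz$, and define $w$ by $U_sS_az=\tau_wS_aU_sz$. We apply $f^{-i}$ to this equation, with $i$ a small multiple of $\log1/\delta$. Then $|L^{-i}a|$ and $|L^{-i}s|$ are at most $C_R\delta^{\theta'}$, where $\theta'>0$ depends only on $L$. By \eqref{est} and (F1), $|w|=|L^{-i}w|\le C_R\delta^{\theta\theta'/2}$. The lemma follows from the same two estimates and the equation $f^jU_sz'=S_{L^ja}\,\tau_{L^j(v+w)}f^jU_sz$.
\end{proof}

Now we define the measures to be coupled. We use Gaussian weights because they are reproduced exactly under iteration, which replaces a Markov partition. For $y\in\w^u(x)$ let
$$
\varrho(x,y)=\prod_{j\ge1}J_1(f^{-j}x)/J_1(f^{-j}y),
$$
and let $m_x$ be the measure on $E^u$ that corresponds to $\varrho(x,\cdot)\,m^u$ under the map $t\mapsto U_tx$. It depends continuously on $x$, and the measures of balls grow at most polynomially, uniformly in $x$. Let $\gamma$ be the standard Gaussian density on $E^u$. Then $Z(x)=\int\gamma\,dm_x$ is positive and continuous on $\T^d$. We let $\nu_x$ be the image of the probability measure $\gamma\,m_x/Z(x)$ under $t\mapsto U_tx$.

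For $n\ge1$ let $\gamma_n$ be the centered Gaussian density on $E^u$ with covariance $I-L^{-n}(L^{-n})^{*}$. Then $\gamma(t)=\int\gamma_n(s)\,J^n\,\gamma(L^n(t-s))\,ds$. Also $\varrho(x,\cdot)=\varrho(x,y)\varrho(y,\cdot)$ and $f^n_*(\varrho(y,\cdot)m^u)=J_n(y)^{-1}\varrho(f^ny,\cdot)m^u$. Combining these identities we obtain
\begin{equation}\label{mix}
f^n_*\nu_x=\int\nu_{f^nU_sx}\;p_n(x,s)\,ds,\qquad
p_n(x,s)=\gamma_n(s)\,\frac{J^n}{J_n(U_sx)}\,\frac{\varrho(x,U_sx)\,Z(f^nU_sx)}{Z(x)} .
\end{equation}
Thus a $\nu_x$-random point has the form $U_{s+L^{-n}t}\,x$, where $s$ has density $p_n(x,\cdot)$ and $t$ has distribution $\gamma\,m_y/Z(y)$ with $y=f^nU_sx$. Both $t$ and $s+L^{-n}t$ have uniformly bounded moments, so the densities $p_n(x,\cdot)$ form a tight family. By \eqref{est}, the sum over $0\le j<n$ of the distances from the $j$-th iterate of this point to $f^jU_sx$ has expectation at most $C$.

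\begin{proof}[Proof of Proposition \ref{flatB}]
For probability measures on $\T^d$, let $\mathcal D_N(\nu,\nu')$ be the minimum over couplings of the expectation of $\sum_{0\le j<N}\dist(f^jy,f^jy')$. Let $D_N=\sup_{x,x'}\mathcal D_N(\nu_x,\nu_{x'})$. We first show that $D_N=o(N)$.

Fix $\eta>0$, let $\delta$ be small, and put $K=\lfloor\delta^{-\theta\theta_1/2}\rfloor$. Suppose that $z'$ is $\delta$-close to $z$. By Lemma \ref{stay},
$$
|\log J_K(U_sz)-\log J_K(U_sz')|\le C_RK\delta^{\theta\theta_1}\quad\text{for }|s|\le R .
$$
So $p_K(z,s)/p_K(z',s)\to1$ as $\delta\to0$, uniformly in $z$, $z'$, and $|s|\le R$. By tightness, for large $R$ and small $\delta$ we can use the same $s$ with $|s|\le R$ for both points with probability at least $1-\eta/2$. After time $K$ we use optimal couplings of the measures in \eqref{mix}. For small $\delta$ this gives
\begin{equation}\label{phase2}
\mathcal D_N(\nu_z,\nu_{z'})\le\eta K+D_{N-K}\quad\text{for }N\ge K .
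\end{equation}

Now let $x$ and $x'$ be arbitrary, and let $n$ be the least integer with $\|L^{-n}|_{E^u}\|\le\delta^{N_0}$. Then $n\le N_1\log1/\delta$, where $N_1$ depends only on $L$. We take $\Theta$ from Lemma \ref{approach} for the points $f^nx$ and $f^nx'$. The map $s\mapsto s'=L^{-n}\Theta(L^ns)$ preserves the Lebesgue measure, $|s'-s|\le1$, and $f^nU_{s'}x'$ is $\delta$-close to $f^nU_sx$. By \eqref{mix}, the densities $p_n$ are at least $ce^{-\kappa n}$ on the ball of radius $2$. So we can couple $p_n(x,\cdot)$ and $p_n(x',\cdot)$ in such a way that the points at time $n$ are $\delta$-close on an event of probability $p=c\,\delta^{\kappa N_1}$. Using \eqref{phase2} we get
$$
D_N\le n+(1-p)D_{N-n}+p\,(\eta K+D_{N-n-K})\quad\text{for }N\ge n+K .
$$
Since $D_N\le N$, induction on $N$ yields
$$
D_N\le\frac{n+p\eta K}{n+pK}\,N+n+K .
$$
If $\kappa N_1<\theta\theta_1/2$, then $n/(pK)\to0$ as $\delta\to0$. Hence $\limsup D_N/N\le\eta$, and so $D_N=o(N)$.

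Let $\nu$ be any absolutely continuous probability measure on a leaf $\w^u(x)$. We approximate its density in $L^1(m_x)$ by a nonnegative continuous compactly supported function, and then by the convolution of this function with $J^n\gamma(L^n\,\cdot\,)$. This shows that $\nu$ is arbitrarily close in total variation to a mixture of the measures $f^{-n}_*\nu_y$ with a fixed $n$. By \eqref{mix}, $\nu_0$ is also such a mixture. Therefore $\mathcal D_N(\nu,\nu_0)=o(N)$.

Finally, let $\mu$ be the Lebesgue measure and let $P$ be a finite partition with piecewise smooth boundaries. We refine a measurable partition into local unstable leaves by $P_{(-\infty,0)}$. By the Borel--Cantelli lemma the result is subordinate to $\w^u$, so its conditional measures $\mu_x$ are absolutely continuous on the leaves. Dominated convergence gives $\int\mathcal D_N(\mu_x,\nu_0)\,d\mu=o(N)$. By convexity $\mathcal D_N(\mu,\nu_0)=o(N)$, and hence $\int\mathcal D_N(\mu_x,\mu)\,d\mu=o(N)$. If two points at distance less than $r$ lie in different elements of $P$, then they lie in the $r$-neighborhood of $\partial P$. Using convexity of $\bar d$ we conclude that
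$$
\int\bar d(\lambda_N^x,\lambda_N)\,d\mu\le\frac1{rN}\int\mathcal D_N(\mu_x,\mu)\,d\mu+Cr .
$$
Letting $N\to\infty$ and then $r\to0$, we see that $P$ is very weak Bernoulli. Since $P$ can be taken arbitrarily fine, $f$ is Bernoulli.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
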